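\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\LG}{\mathfrak g}
\newcommand{\M}{\mathcal M}
\newcommand{\Al}{\mathcal A}
\newcommand{\lt}{\widehat{\mathcal L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title[The exact rate of mixing of compact extensions]{The exact rate of mixing for almost every compact extension of an expanding map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a smooth expanding Markov map of the interval $I$, $\varphi$ a smooth potential of pressure zero, and $\G$ any non-trivial compact connected Lie group. We prove that for almost every smooth skew function $\tau:I\to\G$, the spectral radius of the transfer operator twisted by an irreducible representation $\pi$ converges to $e^{P(2\varphi)/2}$ as $\pi\to\infty$. Moreover its eigenvalues approach every point of the circle of that radius. This gives both inequalities of the conjecture of Dolgopyat and Pollicott, in the smooth category, for abelian and non-abelian groups. As a consequence $e^{P(2\varphi)/2}$ is the exact rate of mixing, up to finitely many resonances.
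\end{abstract}

\maketitle

\section{Introduction}

Skew products with an expanding base and a compact group in the fibre are the first examples of chaotic systems with a neutral direction. They usually mix exponentially fast, and the subject of this paper is the value of the exponent. Let $T$ be an expanding Markov map of $I=[0,1]$, let $\G$ be a non-trivial compact connected Lie group, and let $\tau:I\to\G$ be smooth. The map
$$\widehat T(x,g)=(Tx,\tau(x)g)$$
preserves the product $\widehat\mu_\varphi$ of an equilibrium state $\mu_\varphi$ of $T$ with Haar measure. We normalize the potential by $P(\varphi)=0$, where $P$ is the topological pressure, and study
$$C_\varphi(F,H)(n)=\int (F\circ\widehat T^n)\,H\,d\widehat\mu_\varphi-\int F\,d\widehat\mu_\varphi\int H\,d\widehat\mu_\varphi .$$

For the SRB measure, Dolgopyat \cite{Dol} proved that correlations generically decay exponentially, and asked for effective estimates. In the analytic category, Naud \cite{Naud} found an infinite dimensional cone of observables whose rate of decay is no better than $e^{\gamma(\G)P(2\varphi)-\epsilon}$. His constant is $\gamma(\G)=(1+\frac12\dim\G)/\mathrm{rank}(\G)$.\footnote{The value $1/2$ given at the end of \cite{Naud} for $SU_2$ and $SO_3$ depends on Proposition 5.2 there, which overlooks multiplicities: for constant $\tau=e$ the determinant is the $(\dim\pi)^2$-th power of a fixed function. We use no estimate from \cite{Naud}.} The diagonal approximation of Dolgopyat and Pollicott \cite{DP} suggests that the true rate is
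$$\rho_*:=e^{P(2\varphi)/2}.$$
In the form of \cite[Conjecture 2.2]{Naud}, where $\G$ is the circle, the prediction is that for generic $\tau$ the spectral radius of the transfer operator in the $q$-th Fourier mode tends to $\rho_*$. Faure and Weich \cite{FW} made the same prediction for open maps. See \cite{Moy} for geodesic flows and a recent discussion.

The closest results in the literature are the following. For the SRB measure of a circle map with minimal expansion rate $E_{\min}$, Tsujii \cite{Tsu} and Faure \cite{Faure} obtained the upper bound $E_{\min}^{-1/2}$ for abelian extensions, under a transversality condition. Arnoldi \cite{Arn} extended it to $SU_2$. This bound equals $\rho_*$ for linear maps and is larger in general. Faure and Weich \cite{FW} justified the diagonal approximation up to twice the Ehrenfest time, and obtained an upper bound which stays above $\rho_*$. For random abelian $\tau$, Gossart \cite{Gos} showed that traces are Gaussian up to a time of the order of the Ehrenfest time. In the opposite direction, Naud \cite{Naud2} produced circle extensions of Anosov maps having an eigenvalue of modulus at least $\rho_*-\epsilon$ in some non-zero mode.

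\bigskip\noindent
We now fix the setting. The interval $I$ is a union of $k\geq2$ closed intervals with disjoint interiors, and $T$ maps each of them onto $I$. The inverse branches $\gamma_1,\dots,\gamma_k$ are $C^\infty$ on $I$ and satisfy $0<|\gamma_i'|<\theta<1$. The potential $\varphi:I\to\R$ is $C^\infty$.

The space $C^\infty(I,\G)$ is a Polish group, and we use the standard notion of ``almost every'' in such groups \cite{Chr,HSY}. A property holds for \emph{almost every} $\tau$ if it holds on a Borel set $\mathcal S$ for which there is a random element $\zeta\in C^\infty(I,\G)$, with compactly supported law, such that
$$\Prob(\tau_0\zeta\tau_1\in\mathcal S)=1\qquad\text{for all }\tau_0,\tau_1\in C^\infty(I,\G).$$
Our $\zeta$ is explicit and can be taken arbitrarily close to the identity.

\begin{thm}\label{main}
For almost every $\tau\in C^\infty(I,\G)$ the following holds.
\begin{enumerate}
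\item For every $\rho>\rho_*$ there is a finite set $\mathcal R\subset\{\rho\leq|\lambda|<1\}$ such that for all $F,H\in C^\infty(I\times\G)$,
$$C_\varphi(F,H)(n)=\sum_{\lambda\in\mathcal R}Q_\lambda(n)\lambda^n+O(\rho^n),$$
where the $Q_\lambda$ are polynomials depending on $F$ and $H$.
\item For every $0<\rho<\rho_*$ there is an infinite dimensional real vector space of smooth observables in which every $F\neq0$ satisfies
$$\limsup_{n\to\infty}|C_\varphi(F,F)(n)|^{1/n}\geq\rho .$$
\end{enumerate}
\end{thm}

\noindent{\bf Remarks.} The generic value of the constant $\gamma(\G)$ is thus $1/2$ for every group. The theorem follows from a spectral statement, Theorem \ref{key}, which says that the spectral radius converges to $\rho_*$ along the \emph{whole} sequence of irreducible representations. Some exceptional set is needed in (1), since $\widehat T$ is not mixing for constant $\tau$. Our perturbations are smooth but not analytic. We make no claim about almost every analytic $\tau$, about Baire generic $\tau$, or about a lower bound valid for every $\tau$.

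\bigskip\noindent
Spectral radii are only visible at times much longer than the Ehrenfest time. We reach such times by perturbing $\tau$ on all small scales, an idea also found in \cite{Gos}. The upper bound is then a moment computation in the spirit of random matrix theory \cite{FK}. The lower bound is harder. We must show that a sum of characters over periodic orbits is small only with a probability that is summable over all representations, and a second moment cannot do this. We use a synchronizing code \cite{Gil} to turn the sum into a polynomial in random signs whose top degree part splits into many independent pieces. We then prove an inequality of Littlewood--Offord type for such polynomials.

\bigskip\noindent
In \S2 we state the spectral theorem and deduce Theorem \ref{main}. In \S3 we construct $\zeta$ and outline the argument for the circle. The a priori estimates, on characters and on determinants, occupy \S4 and \S5. The upper bound is proved in \S6 and the lower bound in \S7.

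\section{Representations and twisted transfer operators}

Let $d=\dim\G$. Fix an $\mathrm{Ad}$-invariant inner product on the Lie algebra $\LG$, with orthonormal basis $X_1,\dots,X_d$. Let $\pi$ be an irreducible unitary representation on $V_\pi$, with character $\chi_\pi$. Its Laplace eigenvalue $\kappa_\pi$ is defined by
\begin{equation}\label{casimir}
\sum_{i=1}^d d\pi(X_i)^2=-\kappa_\pi\,\mathrm{Id}.
\end{equation}
Throughout the paper we write
$$\Lambda=3+\sqrt{\kappa_\pi},\qquad L=\log\Lambda .$$
``For large $\pi$'' means for all but finitely many classes $\pi$. The letters $c,C,A$ denote positive constants, independent of $\pi$ and $n$, which may change from line to line.

The twisted transfer operator acts on functions $f:I\to V_\pi$ by
$$\M_\pi f(x)=\sum_{i=1}^k e^{\varphi(\gamma_ix)}\,\pi(\tau(\gamma_ix))\,f(\gamma_ix).$$
A \emph{resonance} is a non-zero eigenvalue of $\M_\pi$ on $C^\infty(I,V_\pi)$. We denote by $\Res(\pi)$ the set of resonances, and by $\rho(\pi)$ their largest modulus (zero if there is none). We recall a classical fact \cite{Rue1,Rue2}. Given $\eta>0$, if $s$ is large enough, independently of $\pi$, then the spectrum of $\M_\pi$ on the Sobolev space $H^s(I,V_\pi)$ in $\{|z|>\eta\}$ consists of finitely many resonances. They have finite multiplicity and smooth generalized eigenfunctions.

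\begin{thm}\label{key}
For almost every $\tau\in C^\infty(I,\G)$ the following holds as $\pi\to\infty$.
\begin{enumerate}
\item $\rho(\pi)=\rho_*+O(L^{-1/10})$.
\item $\max_{|z|=\rho_*}\mathrm{dist}(z,\Res(\pi))\to0$.
\item For every large enough $s$ there is $A$ such that, for any $\rho>\rho_*$ and for large $\pi$, we have $\|\M_\pi^n\|_{H^s\to H^s}\leq\Lambda^A\rho^n$ for all $n\geq0$.
\end{enumerate}
\end{thm}

\noindent{\it Proof of Theorem \ref{main}}. Let $h_\varphi>0$ be the smooth fixed function of the untwisted operator. The adjoint of the isometry $F\mapsto F\circ\widehat T$ of $L^2(\widehat\mu_\varphi)$ is
$$\lt F(x,g)=h_\varphi(x)^{-1}\sum_i e^{\varphi(\gamma_ix)}h_\varphi(\gamma_ix)\,F(\gamma_ix,\tau(\gamma_ix)^{-1}g).$$
On functions of the form
\begin{equation}\label{coef}
h_\varphi(x)^{-1}\langle\pi(g)^{-1}f(x),v\rangle,\qquad |v|=1,
\end{equation}
it acts by $f\mapsto\M_\pi f$. By the Peter--Weyl theorem, a smooth observable is a sum over $\pi$ of $\dim\pi$ such functions, with $\|f\|_{H^s}$ decaying faster than any power of $\Lambda$. By Theorem \ref{key}(3), the large $\pi$ contribute $O(\rho^n)$ in total. For the finitely many others we use the spectral decomposition on $H^s$.

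To finish (1) we must examine the resonances of modulus at least one. Since $\lt$ is a contraction of $C^0$, they lie on the unit circle and have no Jordan blocks. Let $\lt F=\lambda F$ with $F$ smooth and $|\lambda|=1$. Then $F\circ\widehat T=\bar\lambda F$ almost everywhere, so $\lt F^j=\lambda^jF^j$ for all $j\geq1$. By Theorem \ref{key}(1), and because $\rho_*<1$, all the powers $F^j$ lie in one finite dimensional space. Hence $F$ takes finitely many values and is constant. The unit circle therefore contributes only the product of the means.

For (2), take the real span of the real and imaginary parts of the functions (\ref{coef}), where $\pi$ is non-trivial and $f$ is an eigenfunction with eigenvalue of modulus at least $\rho$. This space is infinite dimensional by Theorem \ref{key}(1), and its elements have mean zero. For $F\neq0$ in it, $C_\varphi(F,F)(n)$ is a finite sum $\sum c_\lambda\lambda^n$ with $|\lambda|\geq\rho$, and it is positive at $n=0$. Its generating series therefore has a pole in $\{|z|\leq1/\rho\}$. $\square$

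\section{Random skew functions and the example of the circle}

\subsection{Words and weights}
Let $\Al=\{1,\dots,k\}$. For $w\in\Al^n$ put $\gamma_w=\gamma_{w_1}\circ\dots\circ\gamma_{w_n}$ and $I_w=\gamma_w(I)$, and let $x_w$ be the fixed point of $\gamma_w$. Given $x\in I$, set $y_j=\gamma_{w_j}\circ\dots\circ\gamma_{w_n}(x)$ and
$$\varphi_w(x)=\sum_{j=1}^n\varphi(y_j),\qquad\tau_w(x)=\tau(y_n)\cdots\tau(y_1).$$
Then $\M_\pi^nf(x)=\sum_{w\in\Al^n}e^{\varphi_w(x)}\pi(\tau_w(x))f(\gamma_wx)$. Changing $x$, or one letter of $w$, changes $\varphi_w(x)$ by $O(1)$. By the Ruelle--Perron--Frobenius theorem,
\begin{equation}\label{pressure}
\sum_{w\in\Al^n}e^{\varphi_w(x)}\asymp1,\qquad\sum_{w\in\Al^n}e^{2\varphi_w(x)}\asymp\rho_*^{2n}.
\end{equation}
Let $h>0$ be the leading eigenfunction for the potential $2\varphi$, and set
$$\phi(i,x)=2\varphi(\gamma_ix)+\log h(\gamma_ix)-\log h(x)-P(2\varphi).$$
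This function is Lipschitz in $x$ and satisfies $\sum_ie^{\phi(i,x)}=1$. As $k\geq2$, we have $-C\leq\phi\leq-c$, and hence
\begin{equation}\label{single}
e^{\varphi_w(x)}\leq C\rho_*^ne^{-cn}.
\end{equation}
The same argument applied to $\varphi$ gives $e^{\varphi_w}\leq Ce^{-cn}$, so $\rho_*<1$ by (\ref{pressure}).

\subsection{The perturbation}
For $m\geq2$ put
$$\epsilon_m=e^{-m^{3/2}},\qquad M=M(m)=\lceil m^{5/4}\rceil .$$
Call \emph{extreme} the two words of length $M$ whose intervals are leftmost and rightmost. Each $\gamma_i$ preserves or reverses the order. It follows that an extreme word, with its first letter removed, is $2$-periodic.

Choose $\psi_m\in C_c^\infty((0,1))$ equal to $1$ on $I_w$ for every non-extreme $w\in\Al^M$. Since $|I_w|\geq c^M$, we can arrange that $\|\psi_m\|_{C^s}\leq e^{C_sM}$ for all $s$. For $u\in\Al^m$ let $\psi_u=\psi_m\circ\gamma_u^{-1}$ on $I_u$, and $\psi_u=0$ elsewhere. Let $\xi_u\in\LG$, for all words $u$, be independent and uniform on the cube $\{\sum t_iX_i:|t_i|\leq1\}$. Fix any $m_0\geq2$ and define
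$$\zeta_m(x)=\exp\Big(\epsilon_m\sum_{u\in\Al^m}\psi_u(x)\xi_u\Big),\qquad\zeta=\zeta_{m_0}\zeta_{m_0+1}\zeta_{m_0+2}\cdots .$$
The $C^s$ distance from $\zeta_m$ to the identity is at most $\epsilon_me^{C_sM}$. The product therefore converges in $C^\infty$, uniformly in the $\xi_u$, and the law of $\zeta$ has compact support. In \S6 and \S7 we take $\tau=\tau_0\zeta\tau_1$, with $\tau_0,\tau_1$ arbitrary. We use only two properties.
\begin{itemize}
\item $\tau(y)$ depends on $\xi_u$ only if $y$ is in the interior of $I_u$.
\item If $u\in\Al^m$ and $y\in I_{uw}$ with $w\in\Al^M$ non-extreme, then $\psi_u(y)=1$. In that case $\tau(y)=g\exp(\epsilon_m\xi_u)g'$, where $g$ and $g'$ do not depend on the variables of level $m$.
\end{itemize}

\subsection{The circle}
This paragraph is a guide and is not used in the proofs. For the $q$-th Fourier mode, each interval $I_u$ carries a random phase. If a pair of orbits visits some $I_u$ exactly once, that phase averages out. Pairs which visit every interval twice or not at all weigh hardly more than the diagonal pairs, even for times $n\gg\log q$. This gives the upper bound.

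For the lower bound, we free the phases only on intervals which no orbit can visit more than $K$ times in $n$ steps. The trace becomes a polynomial of degree $K$ in these phases. Such a polynomial may often be small, as is the $K$-th power of a linear form. A sum of many independent $K$-th powers is rarely small, as in Waring's problem. We will choose the intervals so that the top degree part of the trace resembles such a sum.

For non-abelian $\G$ the random factors do not commute, and characters have zeros. The next section deals with this.

\section{Laplacian and a priori bounds on characters}

By (\ref{casimir}), $\|d\pi(X)\|\leq\Lambda|X|$. Hence the $j$-th derivative of $x\mapsto\pi(\tau(x))$ is $O_j(\Lambda^j)$. Weyl's law on $\G$ gives
\begin{equation}\label{weyl}
\dim\pi\leq C\Lambda^{d/2},\qquad\sum_\pi\Lambda^{-d-1}<\infty .
\end{equation}
In this section constants depend only on $\G$, and $\xi,\xi_i^\pm$ are independent and uniform on the cube.

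\begin{lem}\label{mean}
For small $\epsilon>0$ and non-trivial $\pi$, we have $\|\E\,\pi(e^{\epsilon\xi})\|\leq C/(\epsilon\sqrt{\kappa_\pi})$.
\end{lem}
\noindent{\it Proof}. Let $N=\E\,\pi(e^{\epsilon\xi})$. In exponential coordinates, the density of $e^{\epsilon\xi}$ with respect to Haar measure is $\epsilon^{-d}$ times a fixed smooth function on a cube of side $2\epsilon$. Left translation by $e^{tX_i}$ therefore changes it by $O(|t|/\epsilon)$ in $L^1$. Thus $\|d\pi(X_i)N\|\leq C/\epsilon$, and
$\kappa_\pi|Nv|^2=\sum_i|d\pi(X_i)Nv|^2\leq C\epsilon^{-2}|v|^2$. $\square$

\begin{lem}\label{jet}
There are $j_0$ and $A$ with the following property. For every non-trivial $\pi$ and every $g\in\G$, there are a unit vector $X\in\LG$ and $1\leq j\leq j_0$ such that
$$|\Tr(d\pi(X)^j\pi(g))|\geq\Lambda^{-A}.$$
\end{lem}
\noindent{\it Proof}. After a conjugation, $g=e^H$ with $H$ in the Lie algebra $\mathfrak t$ of a fixed maximal torus. Let $N$ be the order of the Weyl group. Weyl's character formula reads
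$$\Delta(H)\chi_\pi(e^H)=\sum_{l=1}^N\pm e^{i\langle\mu_l,H\rangle},$$
where $\Delta$ is a fixed trigonometric polynomial and $|\mu_l|\leq C\Lambda$. The differences $\mu_l-\mu_{l'}$, $l\neq l'$, are non-zero elements of the root lattice. As their number is bounded, there is a unit vector $X\in\mathfrak t$ such that the numbers $\nu_l=\langle\mu_l,X\rangle$ are $c$-separated.

Replace $H$ by $H+tX$ and apply $\prod_{l\geq2}(\partial_t-i\nu_l)$. The right side becomes a function of constant modulus at least $c^{N-1}$. By Leibniz's rule, some derivative of $\chi_\pi(e^{tX}g)$ at $t=0$, of order $j<N$, has modulus at least $\Lambda^{-A}$. If $j\geq1$ we are done. If $j=0$, then (\ref{casimir}) and $\kappa_\pi\geq c$ give the claim with $j=2$ and some $X_i$. $\square$

\medskip
The next lemma controls the contribution of one periodic orbit. We need the inequality of Brudnyi and Ganzburg \cite{BG}: if $f$ is a real polynomial of degree $q$ on a cube in $\R^N$, and $E$ is a subset of relative measure $\lambda$, then $\sup|f|\leq(4N/\lambda)^q\sup_E|f|$.

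\begin{lem}\label{orbit}
There is $A_1$ such that the following holds for large $\pi$. Let $K\leq L^{1/2}$ be odd, let $e^{-L^{2/5}}\leq\epsilon\Lambda\leq e^{-L^{3/10}}$, and let $g_1,\dots,g_K\in\G$. Then
$$F=2^{-K}\Tr\prod_{i=1}^K\pi(g_i)\big(\pi(e^{\epsilon\xi_i^+})-\pi(e^{\epsilon\xi_i^-})\big)$$
satisfies $\Prob(|F|\geq\Lambda^{-A_1})\geq1/2$.
\end{lem}
\noindent{\it Proof}. Put $a=\epsilon\Lambda$ and $q=\lceil L^{3/4}\rceil$. Let $F_q$ be the Taylor polynomial of degree $q$ of $F$, in the $N=2Kd$ coordinates of the $\xi_i^\pm$. On the cube, the homogeneous part of degree $l$ of $F$ is at most $\dim\pi\,(K\sqrt d\,a)^l/l!$. Hence
\begin{equation}\label{trunc}
|F-F_q|\leq\exp(-\tfrac12L^{21/20}).
\end{equation}

Apply Lemma \ref{jet} to $g=g_2\cdots g_Kg_1$, obtaining $X$ and $j$. Consider the terms of $F_q$ which are free of the $\xi_i^-$, of degree $j$ in $\xi_1^+$, and linear in each of $\xi_2^+,\dots,\xi_K^+$. Their sum is
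$$Q=\frac{\epsilon^{j+K-1}}{2^Kj!}\Tr\big(\pi(g_1)d\pi(\xi_1^+)^j\,\pi(g_2)d\pi(\xi_2^+)\cdots\pi(g_K)d\pi(\xi_K^+)\big).$$
Take $\xi_1^+=X$. For each even $i$, take $\xi_i^+=X_{p_i}$ and $\xi_{i+1}^+=\mathrm{Ad}(g_{i+1}^{-1})X_{p_i}$, so that
$$d\pi(\xi_i^+)\pi(g_{i+1})d\pi(\xi_{i+1}^+)=d\pi(X_{p_i})^2\pi(g_{i+1}).$$
By (\ref{casimir}), the sum of the traces over all choices of the $p_i$ is
$$(-\kappa_\pi)^{(K-1)/2}\Tr(d\pi(X)^j\pi(g)).$$
Now $\epsilon\sqrt{\kappa_\pi}\geq a/2$ and $\epsilon\geq\Lambda^{-2}$, while $(a/C)^K=e^{-o(L)}$. So $|Q|\geq\Lambda^{-A}$ at some point of the cube. Since $Q$ has at most $d^{j+K}$ monomials, some coefficient of $F_q$ has modulus at least $\Lambda^{-A}$. The same is then true for one of the two real polynomials $f=\mathrm{Re}\,F_q$, $f=\mathrm{Im}\,F_q$.

By Markov's inequality for derivatives, the coefficients of $f$ are at most $q^{2q}\sup|f|$. By the Brudnyi--Ganzburg inequality, $|f|\geq(9N)^{-q}\sup|f|$ with probability at least $1/2$. As $(9Nq^2)^q=e^{o(L)}$, the lemma follows from (\ref{trunc}). $\square$

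\section{Dynamical determinants and trace formula}

In this section $\tau$ is any smooth function, and constants may depend on it. The point is that they are polynomial in $\Lambda$. We write $\|f\|_s=\|f\|_{L^2}+\|f^{(s)}\|_{L^2}$.

\begin{propo}\label{LY}
Let $\eta>0$. For every large enough integer $s$ there is $A$ such that
$\|\M_\pi f\|_s\leq\eta\|f\|_s+\Lambda^A\|f\|_{L^2}$ for all $\pi$ and $f$.
\end{propo}
\noindent{\it Proof}. Differentiate $\M_\pi f$ $s$ times. The terms containing $f^{(s)}$ have norm at most $C\theta^s\|f^{(s)}\|_{L^2}$, with $C$ independent of $s$. The other terms are bounded by $C_s\Lambda^s\sum_{j<s}\|f^{(j)}\|_{L^2}$. Conclude with the interpolation inequality
$\sum_{j<s}\|f^{(j)}\|_{L^2}\leq\delta\|f^{(s)}\|_{L^2}+C_s\delta^{-s}\|f\|_{L^2}$, where $\delta$ is a small multiple of $\Lambda^{-s}$. $\square$

\medskip
The flat traces of $\M_\pi$ are
$$\mathcal T_n(\pi)=\sum_{w\in\Al^n}\frac{e^{\varphi_w(x_w)}}{1-\gamma_w'(x_w)}\,\chi_\pi(\tau_w(x_w)).$$
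Each term is invariant under cyclic permutation of $w$.

\begin{propo}\label{trace}
For every $\eta>0$ there is $A$ with the following property. For every $\pi$ there is a list $\lambda_1,\dots,\lambda_J$ of elements of $\Res(\pi)$, possibly with repetitions, such that $J\leq\Lambda^A$ and
$$\Big|\mathcal T_n(\pi)-\sum_{j=1}^J\lambda_j^n\Big|\leq\Lambda^A\eta^n\qquad(n\geq1).$$
\end{propo}
\noindent{\it Proof}. We use a triangular decomposition in the manner of Baladi and Tsujii \cite{BT}. Extend $\varphi$, $\tau$ and the $\gamma_i$ smoothly to $\R$, keeping $c\leq|\gamma_i'|\leq\theta$. Then $\mathrm{dist}(\gamma_ix,I)\leq\theta\,\mathrm{dist}(x,I)$. Multiply the formula for $\M_\pi f(x)$ by a cutoff equal to $1$ on $I$ and supported in $(-1,2)$, and regard this interval as part of the circle of length $2\pi$. We obtain an operator $\widetilde\M$ on $V_\pi$-valued functions on the circle. It is bounded on $L^2$, uniformly in $\pi$.

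Fix $1<\beta<1/\theta$. Let $\Pi_j$ be the projection onto the Fourier modes $p$ with $\beta^j\leq1+|p|<\beta^{j+1}$, and give $H^s$ the norm $(\sum_j\beta^{2sj}\|\Pi_jf\|_{L^2}^2)^{1/2}$. Write
$$\widetilde\M=B+S,\qquad B=\sum_{i<j}\Pi_i\widetilde\M\,\Pi_j .$$
Then $\|B\|_{H^s\to H^s}\leq C\sum_{l\geq1}\beta^{-sl}\leq\eta/8$ for all $s\geq s_0$.

A non-zero matrix entry $S_{pp'}\in\mathrm{End}(V_\pi)$ has $1+|p'|\leq\beta(1+|p|)$. It is a sum of oscillatory integrals with phases $p'\gamma_i(x)-px$, whose derivatives have modulus at least $c|p|$ once $|p|$ is large. Integration by parts gives $\|S_{pp'}\|\leq C_l\Lambda^l(1+|p|)^{-l}$ for every $l$. Hence $S$ maps $L^2$ into $C^\infty$, and its trace norm on $H^{s_0}$ is at most $\Lambda^A$. The determinant
$$D(z)=\det\big(1-z(1-zB)^{-1}S\big)$$
is therefore holomorphic for $|z|<8/\eta$. It satisfies $D(0)=1$, and $\log|D|\leq\Lambda^A$ on $|z|\leq R:=4/\eta$. Near zero we have
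$$-\frac{D'(z)}{D(z)}=\sum_{n\geq1}z^{n-1}\Tr(\widetilde\M^n-B^n).$$
We compute these traces in the Fourier basis. The diagonal entries of $B^n$ vanish. Those of $\widetilde\M^n$ are Fourier integrals with phases $p(\gamma_wx-x)$. Make the change of variable $y=\gamma_wx-x\in(-3,3)$ and sum the Fourier series at $y=0$. This gives $\Tr(\widetilde\M^n-B^n)=\mathcal T_n(\pi)$.

Let $z_j=1/\lambda_j$ be the zeros of $D$ in $|z|\leq R/2$, with multiplicity. By Jensen's formula there are at most $\Lambda^A$ of them. By Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Tit},
$$\Big|\frac{D'(z)}{D(z)}-\sum_j\frac1{z-z_j}\Big|\leq\Lambda^A\qquad\text{for }|z|\leq R/4=1/\eta .$$
Cauchy's inequalities give the stated estimate.

It remains to see that each $\lambda=\lambda_j$ is a resonance. There is $f\neq0$ in $H^{s_0}$ with $\widetilde\M f=\lambda f$. Then $f=(\lambda-B)^{-1}Sf$ is smooth, and its restriction to $I$ satisfies $\M_\pi f=\lambda f$. If this restriction vanished, we would have $|f(x)|\leq C_l\,\mathrm{dist}(x,I)^l$ for all $l$. This would give $|\lambda^nf|\leq C_lC^n\theta^{ln}$, and so $f=0$. $\square$

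\section{The upper bound}

From now on $\tau=\tau_0\zeta\tau_1$ is random.

\begin{propo}\label{upper}
Almost surely, for large $\pi$ and all $0\leq n\leq L^{11/10}$,
$$\|\M_\pi^n\|_{H^1\to L^2}\leq\Lambda^{d+2}\rho_*^n .$$
\end{propo}

We begin with a count of words. Continue $W\in\Al^N$ by the tail $111\cdots$. The \emph{window} at a position $j\leq N$ is $W_j\cdots W_{j+m-1}$. Call $j$ \emph{unique} if no other position $j'\leq N$ has the same window.

\begin{lem}\label{count}
The sum of $e^{\varphi_W(x)}$ over the $W\in\Al^N$ with at most $t$ unique positions is at most
$$\rho_*^N\exp\Big(C\big(t+N\theta^m+(1+N/m)\log(N+1)\big)\Big).$$
\end{lem}
\noindent{\it Proof}. Let $\phi_j=\phi(W_j,z_j)$, where $z_j$ is the point coded by $W_{j+1}W_{j+2}\cdots$. Then
$\varphi_W(x)=N\log\rho_*+\frac12\sum_{j\leq N}\phi_j+O(1)$.
Call $j$ \emph{last} if its window occurs at no position in $(j,N]$. Positions with equal windows have the same $\phi_j$ up to $O(\theta^m)$. Group the positions by window. Since $-C\leq\phi_j\leq0$, we get
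\begin{equation}\label{half}
\tfrac12\sum_{j\leq N}\phi_j\leq\sum_{j\text{ last}}\phi_j+Ct+CN\theta^m .
\end{equation}
Let $j_1$ be the first position which is not last. Inductively, let $j_{i+1}$ be the first position $\geq j_i+m$ which is not last. For each $i$ choose $j_i'\in(j_i,N]$ with the same window as $j_i$. There are at most $(N^2+1)^{1+N/m}$ possible lists $(j_i,j_i')_i$.

Call $j$ \emph{covered} if it lies in some $[j_i,j_i+m)$. In that case $W_j=W_{j+j_i'-j_i}$ is determined by the list and the later letters. Uncovered positions are last, so (\ref{half}) remains true with the sum on the right restricted to them. Now fix the list, and sum $\exp(\sum_{j\text{ uncovered}}\phi_j)$ over $W_1$, then over $W_2$, and so on. A covered letter gives one term of weight $1$, and an uncovered letter gives $\sum_ie^{\phi(i,z_j)}=1$. Each list thus contributes at most $1$. $\square$

\medskip
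\noindent{\it Proof of Proposition \ref{upper}}. Take $m=\lceil\sqrt L\,\rceil$, and fix $x\in I$ and $1\leq n\leq L^{11/10}$. For $w,w'\in\Al^n$, let $y_1,\dots,y_{2n}$ be the points attached to $(w,x)$ followed by those attached to $(w',x)$. Call $u\in\Al^m$ \emph{isolated} if exactly one index $j$ has $y_j$ in the interior of $I_u$, and moreover $\psi_u(y_j)=1$.

Suppose that there are $l$ isolated words. Each of their variables $\xi_u$ occurs once in the product $\pi(\tau_{w'}(x)^{-1}\tau_w(x))$, through a factor $\pi(e^{\pm\epsilon_m\xi_u})$. Condition on all the other variables. The remaining factors are then fixed unitary matrices, and Lemma \ref{mean} gives, for large $\pi$,
\begin{equation}\label{decay}
\big|\E\,\chi_\pi(\tau_{w'}(x)^{-1}\tau_w(x))\big|\leq\dim\pi\cdot\Lambda^{-l/2}.
\end{equation}

We claim that the number of unique positions of $W=ww'$ is at most
\begin{equation}\label{uniq}
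l+4(m+M)+(m+1)\Big(1+\frac{2n}{M-2}\Big).
\end{equation}
Discard the final $m+M$ positions of $w$ and of $w'$. Discard also the unique positions whose window $u$ has one of these $2(m+M)$ points in the interior of $I_u$. Let $j$ be a remaining unique position, with window $u$. No point other than $y_j$ lies in the interior of $I_u$. So $u$ is isolated, unless the $M$ letters following it form an extreme word.

In the latter case, $[j+m+1,j+m+M)$ lies in a maximal interval $[a,a')$ on which $W$ is $2$-periodic. If $j\geq a$, the windows at $j$ and $j+2$ would coincide. Hence $a-m-1\leq j<a$. These maximal intervals have length at least $M-1$, and two of them share at most one position. So there are at most $1+2n/(M-2)$ of them, which proves the claim.

If $l\leq m$, then (\ref{uniq}) is $O(L^{39/40})$. By Lemma \ref{count}, the sum of $e^{\varphi_w(x)+\varphi_{w'}(x)}$ over these pairs is at most $e^{o(L)}\rho_*^{2n}$. For the other pairs we use (\ref{decay}), (\ref{pressure}) and $\Lambda^{-m/2}\leq\rho_*^{2n}$. Thus, for any non-random numbers $|c_w|\leq1$,
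\begin{equation}\label{moment}
\E\,\Big\|\sum_{w\in\Al^n}c_we^{\varphi_w(x)}\pi(\tau_w(x))\Big\|_{HS}^2\leq\Lambda\dim\pi\cdot\rho_*^{2n}.
\end{equation}

Let $(e_p)_{p\geq0}$ be the cosine basis of $I$, normalized by $\sup|e_p|=1$. Let $N_{n,p}(x)$ be the matrix in (\ref{moment}) with $c_w=e_p(\gamma_wx)$, and put
$$Z_n=\sum_p(1+p^2)^{-1}\int_I\|N_{n,p}(x)\|_{HS}^2\,dx .$$
Expanding $f$ in cosines gives $\|\M_\pi^nf\|_{L^2}\leq CZ_n^{1/2}\|f\|_{H^1}$. By (\ref{moment}) and Markov's inequality, $\Prob(Z_n>\Lambda^{2d+3}\rho_*^{2n})\leq C\Lambda^{-d-2}$. By (\ref{weyl}) this is summable over $n\leq L^{11/10}$ and $\pi$. The Borel--Cantelli lemma finishes the proof. $\square$

\section{The lower bound and the end of the proof}

For a polynomial $p(z)=\sum_{j\geq1}p_jz^j$, write $\mathcal T(p,\pi)=\sum_jp_j\mathcal T_j(\pi)$.

\begin{propo}\label{lower}
There are integers $n(\pi)\sim L^{11/10}$ and a constant $A_2$, independent of $\tau_0$ and $\tau_1$, with the following property. For each large $\pi$ let $p_\pi$ be a non-random monic polynomial of degree $n(\pi)$ with $p_\pi(0)=0$. Then almost surely, for large $\pi$,
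$$|\mathcal T(p_\pi,\pi)|\geq\Lambda^{-A_2}\rho_*^{n(\pi)}.$$
\end{propo}

\subsection{An inequality of Littlewood--Offord type}
The proof of the next lemma uses Weyl differencing of the characteristic function. In the Littlewood--Offord literature this is known as decoupling \cite{CTV,KS}. Here $\|\cdot\|_2$ is the $\ell^2$ norm of the coefficients.

\begin{lem}\label{LO}
Let $K\geq3$ and $\delta,\sigma>0$. Let $f$ be a real multilinear polynomial of degree at most $K$ in independent uniform signs. Suppose that the signs are partitioned into sets $\mathcal C_{i,\nu}$, with $1\leq i\leq K$ and $1\leq\nu\leq r$. Suppose that the homogeneous part of degree $K$ of $f$ is $\sum_\nu f_\nu$, where:
\begin{enumerate}
\item each monomial of $f_\nu$ has one variable from each of $\mathcal C_{1,\nu},\dots,\mathcal C_{K,\nu}$;
\item all coefficients of the $f_\nu$ have modulus at most $5^{-K}\delta$;
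\item $\|f_\nu\|_2\geq\sigma$ for at least $r'$ values of $\nu$.
\end{enumerate}
Then, with an absolute constant $C$,
$$\Prob(|f|\leq\delta)\leq C\big(\delta/\sigma+\exp(-18^{-K}r'/5)\big).$$
\end{lem}
\noindent{\it Proof}. Esseen's inequality \cite{Ess} states that
$\Prob(|f|\leq\delta)\leq C\delta\int_0^{1/\delta}|\E e^{itf}|\,dt$.
It is therefore enough to show that $|\E e^{itf}|\leq\exp(-18^{-K}r'/5)$ when $1/\sigma\leq t\leq1/\delta$. Put $y=18^{-K/2}/(\sqrt2\,t)$, so that $5^{-K}\delta\leq y\leq\sigma$.

Fix $\nu$ as in (3). Given subsets $\mathcal C'_{i,\nu}\subset\mathcal C_{i,\nu}$, let $f_\nu'$ be the sum of the terms of $f_\nu$ whose variables all lie in these subsets. Choose the subsets minimal subject to $\|f'_\nu\|_2\geq y$. Then $\|f_\nu'\|_2\leq\sqrt2\,y$. Indeed, if all the subsets are singletons, this follows from (2). Otherwise, splitting one of them into two non-empty parts writes $f'_\nu$ as an orthogonal sum of two polynomials of norm less than $y$. For the other $\nu$ take empty subsets.

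Condition on the signs outside the chosen subsets. Let $z_i$ be the vector of signs in $\bigcup_\nu\mathcal C'_{i,\nu}$, and let $z_i^0,z_i^1$ be independent copies of it. Applying the Cauchy--Schwarz inequality once in each $z_i$ gives
$$|\E e^{itf}|^{2^K}\leq\E\exp\Big(it\sum_{\omega\in\{0,1\}^K}(-1)^{|\omega|}f(z_1^{\omega_1},\dots,z_K^{\omega_K})\Big).$$
The alternating sum kills every monomial which misses some $z_i$, in particular all those of degree less than $K$. It therefore equals $\sum_\nu Y_\nu$, where $Y_\nu=f_\nu'(z^0-z^1)$. These random variables are independent and symmetric.

For $\nu$ as in (3), the number $v=t^2\E Y_\nu^2=2^Kt^2\|f'_\nu\|_2^2$ lies in $[9^{-K}/2,9^{-K}]$. Bonami's inequality \cite[Chapter 9]{OD} gives $\E Y_\nu^4\leq9^K(\E Y_\nu^2)^2$, so $t^4\E Y_\nu^4\leq v$. Hence
$$0\leq\E\cos(tY_\nu)\leq1-\frac v2+\frac v{24}\leq1-\frac{9^{-K}}5 .$$
Multiply over $\nu$, take the $2^K$-th root, and remove the conditioning. $\square$

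\subsection{Proof of Proposition \ref{lower}}
Let $b$ be the smallest integer with $\epsilon_{2b}\Lambda\leq e^{-\sqrt b}$, and put $\epsilon=\epsilon_{2b}$. Then $b\asymp L^{2/3}$, and $\epsilon\Lambda\geq e^{-C\sqrt b}$ by minimality. Let $K$ be the largest odd integer with $Kb\leq L^{11/10}$, so that $K\asymp L^{13/30}$. For large $\pi$, the pair $(K,\epsilon)$ satisfies the hypotheses of Lemma \ref{orbit}. Set
$$n=n(\pi)=Kb,\qquad\ell=\lceil\sqrt L\,\rceil,\qquad r=\lfloor2^{\ell-1}/K\rfloor .$$

\medskip\noindent{\it Step 1: a code.} Give distinct labels in $\{1,2\}^{\ell-1}$ to the pairs $(i,\nu)$, where $i\in\Z/K\Z$ and $1\leq\nu\leq r$. We call $\nu$ the \emph{colour}. A \emph{block of type} $(i,\nu)$ is a word $v\in\Al^b$ such that:
\begin{itemize}
\item $v_1=\dots=v_\ell=1$;
\item $v_j=2$ for $j=\ell+1,\,2\ell+1,\,3\ell+1,\dots$ and for $j=b$;
\item $v_{\ell+2}\cdots v_{2\ell}$ is the label of $(i,\nu)$.
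\end{itemize}
If $2\leq j\leq b$, the interval $[j,j+\ell)$ contains a position where $v$ has a prescribed letter $2$. So no block can start strictly inside another. In any sequence, distinct occurrences of blocks start at least $b$ apart.

Let $\mathcal C_{i,\nu}$ be the set of words $vv'$ with $v$ of type $(i,\nu)$ and $v'$ of type $(i+1,\nu)$. We call these words of length $2b$ \emph{active}. A \emph{chain of colour} $\nu$ is a word $w=v^1\cdots v^K$ with $v^i$ a block of type $(i,\nu)$.

Let $w$ be any word of length $n'\leq n$. The periodic sequence $www\cdots$ has at most $n'/b\leq K$ occurrences of active words per period. If it has exactly $K$, then $n'=n$ and the occurrences are spaced exactly $b$ apart. In that case $w$ is one of the $n$ distinct cyclic permutations of a chain. Conversely, a chain has exactly the $K$ occurrences $v^iv^{i+1}\in\mathcal C_{i,\nu}$, and these words determine it. Each of them is followed by a block. A block contains $112$ after its first letter, so the $M(2b)$ letters after each occurrence do not form an extreme word.

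\medskip\noindent{\it Step 2: the trace as a polynomial.} Condition on all the $\xi_u$ with $u$ not active. For active $u$, realize $\xi_u$ as $\xi_u^{s_u}$, where $\xi_u^+,\xi_u^-$ are independent copies and $s_u$ is an independent uniform sign. Given the $\xi_u^\pm$, regard $\mathcal T(p_\pi,\pi)$ as a multilinear polynomial in the signs.

The term of a word $w$ depends on $s_u$ only if $u$ occurs in $www\cdots$. By Step 1 the polynomial has degree at most $K$, and only chains contribute in degree $K$. For a chain $w$, each of the $K$ variables enters $\pi(\tau_w(x_w))$ once, through the factor
$$\pi(e^{\epsilon\xi_u})=\tfrac12\big(\pi(e^{\epsilon\xi_u^+})+\pi(e^{\epsilon\xi_u^-})\big)+\tfrac{s_u}2\big(\pi(e^{\epsilon\xi_u^+})-\pi(e^{\epsilon\xi_u^-})\big).$$
As $p_\pi$ is monic, the homogeneous part of degree $K$ is $\sum_\nu f_\nu$, with
$$f_\nu=\sum_{w\text{ chain of colour }\nu}a_wF_w\prod_{i}s_{v^iv^{i+1}},\qquad a_w=\frac{n\,e^{\varphi_w(x_w)}}{1-\gamma_w'(x_w)} .$$
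Here $F_w$ is an expression of the form studied in Lemma \ref{orbit}, and its elements $g_i$ are fixed by the conditioning. It depends only on variables $\xi_u^\pm$ of colour $\nu$.

\medskip\noindent{\it Step 3: most of the mass is carried by large coefficients.} In a chain of given colour, $O(K\ell+n/\ell)=o(L)$ letters are prescribed and the others are free. Overwriting the prescribed positions maps $\Al^n$ onto the chains of that colour. This map is $e^{o(L)}$-to-one, and it changes $\varphi_w$ by $o(L)$. So by (\ref{pressure}), for every $\nu$,
$$\sum_{w\text{ chain of colour }\nu}a_w^2\geq\Lambda^{-1}\rho_*^{2n}.$$
Consider the proportion of this sum which comes from chains with $|F_w|\geq\Lambda^{-A_1}$. By Lemma \ref{orbit} its mean is at least $1/2$. It is therefore at least $1/4$ with probability at least $1/3$. These events are independent for different colours. By Hoeffding's inequality, outside an event of probability $e^{-r/72}$, at least $r/4$ colours satisfy
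$$\|f_\nu\|_2^2\geq\tfrac14\Lambda^{-2A_1-1}\rho_*^{2n}.$$

Fix such values of the $\xi_u^\pm$, and put $\sigma=\Lambda^{-A_1-2}\rho_*^n$ and $\delta=\Lambda^{-d-1}\sigma$. Then either the real part or the imaginary part of $\mathcal T(p_\pi,\pi)$ satisfies hypothesis (3) of Lemma \ref{LO} with $r'\geq r/8$. Hypothesis (1) holds by Step 2. Hypothesis (2) holds because $n/L\to\infty$ and, by (\ref{single}),
$$|a_wF_w|\leq Cn\dim\pi\cdot\rho_*^ne^{-cn}\leq5^{-K}\delta .$$
Finally $K=o(\ell)$, so $18^{-K}r/40\geq e^{\sqrt L/2}$. Lemma \ref{LO} now gives, uniformly in the conditioning,
$$\Prob\big(|\mathcal T(p_\pi,\pi)|\leq\delta\big)\leq C\Lambda^{-d-1}.$$
This is summable by (\ref{weyl}). The Borel--Cantelli lemma gives the proposition, with $A_2=A_1+d+3$. $\square$

\subsection{Proof of Theorem \ref{key}}
We apply Proposition \ref{lower} to countably many families of polynomials, chosen below independently of $\tau$. Let $\mathcal S$ be the set of $\tau$ which satisfy the resulting conclusions and that of Proposition \ref{upper}. Each inequality involved is a closed condition on $\tau$, so $\mathcal S$ is Borel. We have shown that $\tau_0\zeta\tau_1\in\mathcal S$ almost surely, for all $\tau_0$ and $\tau_1$. Fix $\tau\in\mathcal S$.

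\medskip\noindent{\it Upper bounds.} Take $\eta=\rho_*/2$ in Proposition \ref{LY}. Iterating it and using Proposition \ref{upper}, we get for large $\pi$ and $n\leq n_0:=\lfloor L^{11/10}\rfloor$
$$\|\M_\pi^nf\|_s\leq\eta^n\|f\|_s+\Lambda^A\sum_{j<n}\eta^{n-1-j}\|\M_\pi^jf\|_{L^2}\leq\Lambda^{A'}\rho_*^n\|f\|_s .$$
By submultiplicativity, $\|\M_\pi^n\|_{H^s\to H^s}\leq\Lambda^{A'}(\rho_*\Lambda^{A'/n_0})^n$ for all $n$. Since $\Lambda^{A'/n_0}=1+O(L^{-1/10})$, this proves (3) and the upper bound in (1).

\medskip\noindent{\it The lower bound in (1).} Take $p_\pi(z)=z^n$ with $n=n(\pi)$. Propositions \ref{lower} and \ref{trace}, with $\eta=\rho_*/2$, give
$$\Lambda^{-A_2}\rho_*^n\leq\Lambda^A\max(\rho(\pi),\eta)^n .$$
Taking $n$-th roots yields $\rho(\pi)\geq\rho_*-O(L^{-1/10})$.

\medskip\noindent{\it Proof of (2).} We argue as in the Jentzsch--Szeg\H{o} theorem. Let $z_0$ run over a countable dense subset of the circle $|z|=\rho_*$, and $\delta$ over the small positive rationals. The compact set
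$$E=\{z:\ |z|\leq\rho_*,\ |z-z_0|\geq\delta\}$$
has logarithmic capacity less than $\rho_*$. The capacity equals the Chebyshev constant \cite[\S5.5]{Ran}. So there are a monic polynomial $Q=\sum Q_iz^i$, of some degree $q$, and $\rho_1<\rho_*$ such that $|Q|\leq\rho_1^q$ on a neighbourhood $E'$ of $E$. After multiplying $Q$ by $z$ and adjusting $\rho_1$ and $E'$, we may assume that $Q(0)=0$. We can then choose $0<\eta<1$ with $\sum|Q_i|\eta^i\leq\rho_1^q$. Take
$$p_\pi(z)=z^{n-qj}Q(z)^j,\qquad n=n(\pi),\quad j=\lfloor n/q\rfloor .$$
Suppose that $\pi$ is large and has no resonance in the disc $|z-z_0|<\delta$. By the upper bound in (1), $\Res(\pi)\subset E'$. Proposition \ref{trace} then gives $|\mathcal T(p_\pi,\pi)|\leq\Lambda^A\rho_1^n$. As $n/L\to\infty$, this contradicts Proposition \ref{lower}. So each of these discs meets $\Res(\pi)$ for large $\pi$, and (2) follows by compactness of the circle. $\square$

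\end{document}
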